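\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{introcor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{cav}{Caveat}

\def\G{\Gamma}
\def\D{\Delta}
\def\Om{\Omega}
\def\a{\alpha}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\Ainf{A_\infty}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\OC{\mathcal{OC}}
\def\E{\mathbf{E}}
\def\bw{\bar w}
\def\str{\operatorname{str}}
\def\wt{\operatorname{wt}}
\def\Sym{\operatorname{Sym}}
\def\Conf{\operatorname{UConf}}
\def\Diff{\operatorname{Diff}}
\def\End{\operatorname{End}}
\def\pt{\mathrm{pt}}

\begin{document}

\title[Rigidity of the moduli space action]
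{Rigidity of the moduli space action on Hochschild co-chains: surfaces with many punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homology of the moduli space of surfaces of genus $g$ with $r$ boundary components and $s$ punctures acts on the Hochschild (co)homology of an $\Ainf$ Frobenius algebra. We determine the kernel of this action, in all homological degrees, for $s\geq 53(2g+r)$. Under a mild regularity condition on the algebras, a class acts non-trivially on some algebra if and only if it is detected by a polynomial in the $\kappa$ classes. Without any such condition, we prove that for $n\geq 106g$ Kontsevich's classes of all finite dimensional cyclic $\Ainf$ algebras span exactly the $\kappa$ ring of $M_{g,n}$. Both results rest on a nilpotence theorem for the factorization homology of framed little discs algebras over families of surfaces.
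\end{abstract}

\maketitle

\section*{Introduction}

There are by now many ways to let surfaces act on the Hochschild complex of a Frobenius algebra. They start from arc families and Sullivan diagrams \cite{K1,K2,TZ}, from ribbon graphs \cite{KS,WW}, or from open field theories \cite{Co,BSZ}. Much less is known about which homology classes of moduli space the resulting representation detects.

This question arises in three places. The first is string topology, where it is posed in \cite{DPR}. Here stable classes act trivially \cite{Ta2,WW}, while certain classes of the harmonic compactification do not \cite{W}; see also \cite{BE}. The second is the classification of two dimensional field theories, which is known in the semisimple case \cite{Te}. The third is Kontsevich's construction \cite{Ko} of classes $Z_{g,n}(A)\in H^*(M_{g,n})$ from a cyclic $\Ainf$ algebra $A$. These classes are homotopy invariant \cite{HL} and multiplicative \cite{AT}, and the one dimensional algebras produce the polynomials in the $\kappa$ classes \cite{I,Mo}. We know of no published result which describes what the remaining algebras add.

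Let $\G_{g,r}^s$ be the mapping class group of a surface of genus $g$ with $r$ boundary components and $s$ unordered punctures. Let $K^*$ be the subring of its cohomology generated by the $\kappa$ classes. An $\Ainf$ Frobenius algebra will be finite dimensional and $\Z/2$--graded, with an even pairing. If it is unital, there are operations
\begin{equation}\label{action}
H_*(\G_{g,r}^s)\otimes HH_*(A)^{\otimes p}\to HH_*(A)^{\otimes q},\qquad p+q=r,\quad p\geq 1.\tag{$*$}
\end{equation}
Their duals are the operations on Hochschild cohomology. We prove:

\begin{introthm}\label{thmA}
Let $s\geq 53(2g+r)$. As $A$ runs through the regular unital $\Ainf$ Frobenius algebras, the matrix coefficients of \eqref{action} span exactly $K^*\subset H^*(\G_{g,r}^s)$. Thus a homology class acts trivially for all these algebras if and only if every polynomial in the $\kappa$ classes vanishes on it.

If $A$ is regular and the algebra $H(A)$ has no simple direct factor, then \eqref{action} is zero.
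\end{introthm}

Regularity is defined in \S\ref{regularsec}. It holds for all strict dg Frobenius algebras, which is the case treated in \cite{K1,K2}. It can fail only if $A$ has a block whose Hochschild homology is finite dimensional and carries a non-zero Connes operator. For surfaces without parameterized boundary we do not need it.

\begin{introthm}\label{thmB}
Let $g\geq 1$ and $n\geq 106g$. The classes $Z_{g,n}(A)$ of all $\Ainf$ Frobenius algebras, unital or not, span exactly the subring $K^*\subset H^*(M_{g,n})$. In particular, they all lie in the span of the classes of the one dimensional algebras.
\end{introthm}

So in each genus the span of Kontsevich's classes is determined for all but finitely many $n$. Neither theorem restricts the degree. They hold up to the virtual cohomological dimension, which grows like $s$, far outside the reach of homological stability.

There is also a consequence for surfaces without punctures. It extends to all degrees, for a large number of outputs, a vanishing theorem of Tamanoi in degree zero \cite{Ta1}.

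\begin{introcor}
Let $M$ be a simply connected closed manifold of positive even dimension. If $p>53(2g+q+1)$, then every class in $H_*(\G_{g,p+q})$ acts as the zero map $H_*(LM)^{\otimes q}\to H_*(LM)^{\otimes p}$ in the rational string topology of \cite{WW}.
\end{introcor}

The proofs have an algebraic and a topological part. A puncture acts as the insertion of a class $w$ in Hochschild cohomology. Away from the simple factors of $H(A)$, the vanishing of traces of nilpotent operators gives $w^3=0$. Regularity says that $y=\D(w^2)$ is a multiple of $w$ there. The topological part shows that these two relations, which hold only in homology, suffice. Let $\cF=\bigoplus_m C_*(\Conf_m(D^2))$ be the framed little discs algebra of unordered configurations, and let $w\in H_0(\cF)$ be the class of one point.

\begin{introthm}\label{thmC}
Let $\cF\to\cH$ be a map of framed little discs algebras in characteristic zero. Suppose that $w^3=0$ and $\D(w^2)\in w\cdot H_*(\cH)$ in the homology of $\cH$. Let $S$ be a compact connected oriented surface with non-empty boundary and first Betti number $\beta$. Let $G$ act on $S$ by orientation preserving diffeomorphisms, and suppose that the homology of $BG$ with coefficients in any local system of $k$--vector spaces vanishes above degree $D$. Then
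\[
H_*\big(\Conf_m(S)_{hG}\big)\longrightarrow H_*\Big(\big(\textstyle\int_S\cH\big)_{hG}\Big)
\]
is zero for $m>26D+\beta+20$.
\end{introthm}

The method of attaching cells and proving vanishing lines is that of Galatius, Kupers and Randal-Williams \cite{GKR}, and we compute with Knudsen's enveloping algebras \cite{Kn1,Kn2}. The simple factors are treated by Teleman's argument \cite{Te}. For Theorem \ref{thmB} we show in addition that an irregular block has a derivation which rescales its pairing, an analogue of the dilations of Seidel and Solomon \cite{SS}. This forces its classes to vanish.

\begin{cav}
The constants are surely not optimal. We prove nothing about surfaces with few punctures or about odd pairings, and we have not been able to remove regularity from Theorem \ref{thmA}.
\end{cav}

In \S1 we recall state sums and decompose an algebra into blocks. In \S2 we derive the relations satisfied by $w$ and express the action through factorization homology. Theorem \ref{thmC} is proved in \S3, which is independent of the first two sections. Theorem \ref{thmB} is proved in \S4, and Theorem \ref{thmA} and the Corollary in \S5.

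\section*{Conventions}
The field $k$ is algebraically closed of characteristic zero, and all (co)homology has coefficients in $k$. We identify $\Z/2$--graded complexes with $2$--periodic ones. Tensor products and colimits are derived. We write $\pm$ for signs that play no role.

The $\kappa_j$, $j\geq1$, are the classes of Arbarello and Cornalba \cite{AC} on $M_{g,n}$. They are pulled back to $\G_{g,r}^s$ by shrinking the boundary circles to punctures. We have $H^*(\G_{g,0}^n)=H^*(M_{g,n})^{\mathbb{S}_n}$.

\section{Ribbon graphs and Frobenius algebras}

\subsection{Algebras and state sums}

\begin{df}
An \emph{$\Ainf$ Frobenius algebra} is a finite dimensional $\Z/2$--graded $\Ainf$ algebra $A$ with an even, non-degenerate, supersymmetric pairing for which the tensors $\la m_j(a_1,\dots,a_j),a_0\ra$ are cyclically invariant. It is \emph{minimal} if $m_1=0$, \emph{strict} if $m_j=0$ for $j\geq 3$, and \emph{unital} if it has a strict unit.

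The \emph{window element} $\bw\in H(A)$ is defined by $\la \bw,b\ra=\str(L_b)$, where $L_b$ is left multiplication on $H(A)$.
\end{df}

The window element is the image of the copairing under multiplication. It is even and central.

\begin{lem}\label{window}
Suppose that the algebra $H(A)$ has a unit. Then it is the product of a factor on which $\bw$ is invertible and a factor on which $\bw^2=0$. The first factor is a product of matrix superalgebras $M_{p|q}$ with $p\neq q$.
\end{lem}

\begin{proof}
Split $H(A)$ into the factors on which $\bw$ is invertible and nilpotent. On the second one $\bw b$ is nilpotent for every $b$, so that $\la\bw^2,b\ra=\str(L_{\bw b})=0$. On the first one the copairing divided by $\bw$ is a separability idempotent, so this factor is a product of simple superalgebras. The queer ones have no even supertrace, and $\bw=0$ on $M_{p|p}$.
\end{proof}

\subsubsection{State sums}
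The oriented ribbon graphs of genus $g$ with $n$ boundary cycles and vertices of valence at least three span a complex which computes $H_*(\G_{g,0}^n)$, for $2g-2+n>0$. Its differential splits vertices. Put the cyclic tensors of $A$ on the vertices and contract along the edges with the copairing. This defines a cocycle, whose class is $Z_{g,n}(A)$ \cite{Ko}.

The class is additive under products of algebras, and it does not change on passing to a minimal model \cite{CL}. Multiplying the pairing by $\lambda$ multiplies it by $\lambda^{2-2g-n}$.

For an even one dimensional algebra, $Z_{g,n}$ is the generating series of the cycles of graphs with prescribed valences. The variables are the structure constants, which are arbitrary. Hence:

\begin{thm}[Igusa \cite{I}, Mondello \cite{Mo}]\label{onedim}
The classes $Z_{g,n}(A_0)$ of the even one dimensional algebras $A_0$ span $K^*$.
\end{thm}

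The algebras with $m_2\neq0$ already span, since they are Zariski dense.

\subsubsection{Adjoining a unit}\label{unitsec}
Let $T$ be a two dimensional odd space with a non-degenerate pairing. For a minimal $A$ put
\[
\tilde A=k1\oplus A\oplus T\oplus k\omega,\qquad \la 1,\omega\ra=1 .
\]
Its cyclic tensors are those of $A$ together with $\la m_2(1,b),b'\ra=\la b,b'\ra$ for all $b,b'\in\tilde A$. This is a unital $\Ainf$ Frobenius algebra.

\begin{lem}\label{unit}
We have $Z_{g,n}(\tilde A)=Z_{g,n}(A)$. If $(A,m_2)$ has a unit, then $(\tilde A,m_2)\cong (A,m_2)\times\Lambda(T)$, and the window element of $\tilde A$ is $(\bw,0)$.
\end{lem}

\begin{proof}
In a non-zero term of the state sum, as many flags are labelled $1$ as are labelled $\omega$. Each new vertex has more flags labelled $1$ than flags labelled $\omega$, and the old vertices have neither. So no new vertex occurs.

If $u$ is the unit of $(A,m_2)$, then $b\mapsto b+\la b,u\ra\omega$ embeds $(A,m_2)$ as a direct factor. The other factor is $\Lambda(T)$, on which all the $\str(L_b)$ vanish.
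\end{proof}

\subsection{Formal geometry and blocks}\label{formalsec}
A minimal $\Ainf$ structure on $A$ is an odd vector field $Q$ with $Q^2=0$ on the formal non-commutative manifold $\Pi A$, vanishing to second order at the origin. An invariant pairing is a constant symplectic form $\Om$ with $L_Q\Om=0$. Hochschild co--cycles are the vector fields commuting with $Q$. They may have a constant term. We use two known facts.

\begin{itemize}
\item[(F1)] An even symplectic form $\Om$ with $L_Q\Om=0$ can be made constant by a diffeomorphism tangent to the identity. The resulting class $Z(Q,\Om)=Z_{g,n}(Q,\Om)$ depends only on the isomorphism class of $(Q,\Om)$ \cite{HL}. The proofs of both statements work over any commutative $k$--algebra and commute with base change.
\item[(F2)] If $(A,m_2)$ has a unit, the closed $2$--forms with the differential $L_Q$ compute the cyclic cohomology of $A$. Cohomologous invariant symplectic forms give isomorphic pairs $(Q,\Om)$ \cite[\S10.2]{KS}.
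\end{itemize}

\begin{df}
A \emph{block} is a minimal $\Ainf$ Frobenius algebra such that $(A,m_2)$ has a unit and is not a product of two algebras.
\end{df}

An even central element of a block is either nilpotent or invertible.

\begin{lem}\label{blocks}
A minimal $A$ for which $(A,m_2)$ has a unit is isomorphic to a product of blocks. If the window element of a block is invertible, then its class lies in $K^*$.
\end{lem}

\begin{proof}
Choose a unital dg algebra $R$ quasi-isomorphic to $A$. A central idempotent of $H(R)$ splits the module $R$ as $P_1\oplus P_2$ in the derived category, with no morphisms of any degree between the summands. So $R\simeq\End(P_1)\times\End(P_2)$. Passing to minimal models, we can assume that $Q$ is a product. Cyclic cohomology is additive on products of homologically unital algebras, so by (F2) we can assume that $\Om$ is a product as well.

If $\bw$ is invertible on a block, then $(A,m_2)=M_{p|q}$ by Lemma \ref{window}. This algebra is separable, so we can assume that $m_j=0$ for $j\geq3$, with a possibly non-constant $\Om$. Its cyclic cohomology is that of $k$, by means of the supertrace. By (F1) and (F2), $A\cong A_0\otimes M_{p|q}$ with $A_0$ one dimensional. Each boundary cycle of a graph then contributes a factor $p-q$, and $Z_{g,n}(A)=\pm(p-q)^nZ_{g,n}(A_0)$.
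\end{proof}

\section{The action on the Hochschild co-chains}

In this section $A$ is a unital $\Ainf$ Frobenius algebra.

\subsection{The open--closed field theory}
Let $\OC$ be the symmetric monoidal $\infty$--category of oriented open--closed bordisms in which every component has incoming or free boundary.

\begin{thm}[\cite{Co,WW,BSZ}]\label{tft}
There is a symmetric monoidal functor $\Phi$ from $\OC$ to $\Z/2$--graded complexes which sends the interval to $A$ and the circle to the Hochschild chain complex $C_*(A,A)$. On bordisms without closed boundary it is given by the state sums. In particular it gives $Z_{g,n}(A)$ on the surfaces whose boundary consists of $n$ free circles.
\end{thm}

Costello's description of the open bordisms by generators and relations does not depend on the target. The extension to closed boundaries is carried out in \cite{BSZ} for any target with geometric realizations. So the theorem applies to $2$--periodic complexes.

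A free boundary circle is homotopically the same as a puncture, and this defines \eqref{action}. The dual $\cH=C_*(A,A)^*$ is a framed little discs algebra. Its homology is
\[
H=HH_*(A)^*\cong HH^*(A,A).
\]
The product is the cup product, and the BV operator $\D$ is dual to Connes' operator $B$ \cite{Co,WW}. The discs with one incoming circle and any number of free circles define a map of framed little discs algebras $\cF\to\cH$. We write $w\in H$ for the image of the point and put $y=\D(w^2)$.

\subsection{Relations}
For $b\in H(A)$ let $[b]\in HH_*(A)$ be the class of the chain of length zero. Define $\iota:H\to H(A)$ by $\la\iota(x),b\ra=x([b])$. This is the constant term of a Hochschild co--cycle, so it is an algebra map to the graded center. Let $\cap$ be the action of $H$ on $HH_*(A)$. Then $x\cap[b]=[\iota(x)b]$.

The annulus with two incoming circles gives a symmetric pairing on $HH_*(A)$, that is a map $c:HH_*(A)\to H$. Comparing bordisms, we obtain
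\[
x\,c(\a)=\pm c(x\cap\a),\qquad \D c(\a)=\pm c(B\a),\qquad w=c([1]).
\]
The annulus with one leg is the graph with one loop, so $\iota(w)=\bw$. Hence
\begin{equation}\label{rels}
xw=\pm c([\iota(x)]),\qquad w^{j+1}=c([\bw^j]),\qquad y=\pm c(B[\bw]).
\end{equation}

In particular $k[w]$ is finite dimensional. Let $e\in k[w]$ be the idempote such that $w$ is invertible on $eH$ and nilpotent on $(1-e)H$.

\begin{lem}\label{cube}
We have $(1-e)w^3=0$. The algebra $eH$ is a product of copies of $k$, and $c$ maps $e\cap HH_*(A)$ isomorphically onto it.
\end{lem}

\begin{proof}
The idempotent $\iota(e)$ gives the decomposition of Lemma \ref{window}, so $(1-e)w^3=c([(1-\iota(e))\bw^2])=0$. By \eqref{rels}, $\iota$ is injective on $eH$. The image is a subalgebra of the center of a product of algebras $M_{p|q}$, and so is a product of copies of $k$. The image of $c$ is an ideal containing $w$, hence it contains $eH$. Finally, $e\cap HH_*(A)$ is dual to $eH$ and has the same dimension.
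\end{proof}

\subsection{Regular algebras}\label{regularsec}

\begin{df}
We call $A$ \emph{regular} if $(1-e)y\in wH$.
\end{df}

\begin{lem}\label{regular}
A strict algebra is regular. In general, $A$ is regular unless its minimal model has a block $A'$ such that $A'$ has non-zero superdimension, $HH_*(A')$ is finite dimensional, and $B\neq0$ on $HH_*(A')$.
\end{lem}

\begin{proof}
The map $c$ is given by a trivalent graph, to whose vertices the further entries of a Hochschild chain are attached \cite{KS,WW}. For a strict algebra it therefore kills the chains of positive length. Thus $y=\pm c(1\otimes\bw)=0$.

In general, suppose that $y(\a)\neq0$ for a class $\a$ in the summand of a block $A'$. Put $f=\iota(c(B\a))$. By \eqref{rels} and the symmetry of $c$,
\[
y(\a)=\pm c(B\a)([\bw])=\pm\str(L_f).
\]
So $B\a\neq0$, the element $f$ is invertible in $A'$, and $A'$ has non-zero superdimension. A co--cycle with invertible constant term is invertible, because the co--chains are complete for the filtration by length. Hence $c$ maps $HH_*(A')$ onto its own dual, which is possible only in finite dimension.
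\end{proof}

Smooth and proper algebras have $B=0$ in the $\Z$--graded case \cite{Kal}, and the degeneration conjecture of \cite{KS} predicts the same in the $\Z/2$--graded case. We know of no irregular algebra.

\subsection{Factorization homology}
Let $S$ be a compact connected oriented surface with non-empty boundary. We write $\int_S$ for the factorization homology of its interior \cite{AF}. Then $\int_S\cF=\bigoplus_mC_*(\Conf_m(S))$. We consider two situations.
\begin{itemize}
\item[(a)] $S$ has genus $g$, with $p\geq1$ incoming and $q$ outgoing circles, and $G=\Diff(S,\partial S)$. We fix $p$ cycles in $C_*(A,A)$ and $q$ cycles in $\cH$.
\item[(b)] $S$ has genus $g\geq1$ and one free boundary circle, and $G=\Diff^+(S)$.
\end{itemize}

\begin{prop}\label{factor}
There is a map $\phi:(\int_S\cH)_{hG}\to k$ of $\Z/2$--graded complexes whose composite with $C_*(\Conf_m(S)_{hG})\to(\int_S\cH)_{hG}$ is the following class. In case {\rm(a)} it is the matrix coefficient of \eqref{action} on $\G_{g,p+q}^m$ given by the chosen cycles. In case {\rm(b)} it is the pull-back of $Z_{g,m+1}(A)$ to $M_{g,m+1}/\mathbb{S}_m$.
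\end{prop}

\begin{proof}
The complex $\int_S\cH$ is the colimit of $\cH^{\otimes j}$ over the embeddings of $j$ discs in $S$. The complement of such an embedding is a morphism of $\OC$ with $j$ additional outgoing circles. Applying $\Phi$ and inserting the fixed cycles gives a map $\cH^{\otimes j}\to k$.

Nesting discs amounts to composing with the genus zero bordisms which define the algebra structure of $\cH$. By functoriality of $\Phi$, these maps therefore form a cocone, naturally in $G$. This defines $\phi$. Restricting to $\cF$ means filling the discs with discs that have free circles. By functoriality again, the result is the value of $\Phi$ on $S$ with $m$ additional free circles.
\end{proof}

By \cite{H2}, Theorem \ref{thmC} applies with $D=4g+2r-2$ and $\beta=2g+r-1$ in case (a), where $r=p+q$. In case (b) it applies with $D=4g-3$ and $\beta=2g$. Its bound becomes
\begin{equation}\label{bounds}
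m>106g+53r-33\quad\text{in case (a)},\qquad m>106g-58\quad\text{in case (b)}.
\end{equation}

\section{Cell attachments for framed little discs algebras}

In this section we prove Theorem \ref{thmC}. We work with $\Z$--graded chain complexes that carry an additional non-negative \emph{weight}. The summand $C_*(\Conf_m(D^2))$ of $\cF$ has weight $m$.

\subsection{Preliminaries}
Write $\E(X)$ for the free unital $E_2$--algebra on $X$. The underlying $E_2$--algebra of $\cF$ is $\E(w)$. In its homology $\D w=0$, and $y=\D(w^2)=\pm\{w,w\}$.

The forgetful functor from framed little discs algebras to $E_2$--algebras preserves colimits. It takes the free algebra on $X$ to $\E(C_*(S^1)\otimes X)$. So attaching a framed cell $\xi$ along a class $x$ means attaching two $E_2$--cells, namely $\xi$ along $x$ and $\xi'$ along $\pm\D x$.

We use the following results of Knudsen \cite{Kn1,Kn2}. There is a colimit preserving functor $U_2$ from dg Lie algebras to $E_2$--algebras which takes the free Lie algebra on $X[1]$ to $\E(X)$. For a framed surface $\Sigma$ there is an equivalence
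\begin{equation}\label{knudsen}
\int_\Sigma U_2(L)\simeq C^{\mathrm{Lie}}_*\big(C_c^*(\Sigma)\otimes L\big),
\end{equation}
which is natural for embeddings and compatible with disjoint unions.

\subsection{The universal algebra}
Choose $a\in H_1(\cH)$ with $y=wa$. Form the framed little discs algebra $R$ from $\cF$ in three steps:
\begin{itemize}
\item[i)] adjoin a free generator $a$;
\item[ii)] attach a cell $\eta$ along $y-wa$;
\item[iii)] attach a cell $\zeta$ along $w^3$.
\end{itemize}
By hypothesis the map $\cF\to\cH$ extends to $R$, after forgetting weights. The $E_2$--cells of $R$ are listed below. We put $\eps=\text{degree}+1-\text{weight}$.
\[
\begin{array}{c|ccccccc}
 & w&a&a'&\eta&\eta'&\zeta&\zeta'\\ \hline
\text{weight}&1&1&1&2&2&3&3\\
\text{degree}&0&1&2&2&3&1&2\\
\eps&0&1&2&1&2&-1&0
\end{array}
\]
By the BV relation, $\eta'$ is attached along $\pm\{w,a\}\pm wa'$.

Attach $\zeta$ in filtration one and the other cells in filtration zero. This makes $R$ a filtered algebra. Let $M_i$ be the $i$--th step of the induced filtration of $\int_SR$. We obtain $G$--equivariant maps
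\begin{equation}\label{tower}
\int_S\cF\to M_0\to M_1\to M_2\to\cdots\to\int_S\cH .
\end{equation}

A collar of a boundary interval of $S$ makes $\int_SR$ a filtered module over $R$. This structure need not be $G$--equivariant. Let $\mu:M_i\to M_i$ be multiplication by $w$. Since $w^3$ is a boundary in filtration one,
\begin{equation}\label{null}
\text{the composite}\quad M_i\xrightarrow{\ \mu^3\ }M_i\to M_{i+1}\quad\text{is null-homotopic.}
\end{equation}

\subsection{A Lie algebra}
Let $L$ be the free graded Lie algebra on the seven letters of the table, with degrees raised by one. Give it the differential
\[
d\eta=[w,w],\qquad d\eta'=[w,a],
\]
all other letters being cycles. On $L$, the number $\eps$ is the degree minus the weight, and it is additive under brackets. Let $l$ count the letters $\zeta$ and $\zeta'$. Then $\eps\geq-l$.

\begin{lem}\label{lie}
Every non-zero homogeneous class in $H(L)$ satisfies
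\[
\wt\leq3\eps+1+7l.
\]
The part of $H(L)$ with $l=0$ and $\eps=0$ is spanned by $w$. The part with $l=0$ and $\eps=1$ is spanned by $a$ and $[w,\eta]$.
\end{lem}

\begin{proof}
The complex $L$ is a direct summand of its enveloping algebra, which is the tensor algebra on the seven letters. So we may prove the inequality there. Filtering by the number of letters $\eta'$, we may also discard the differential of $\eta'$.

Consider first $T_0=k\la w,\eta\ra$, with $d\eta=2w^2$. The subcomplex $w^2T_0\oplus\eta T_0$ is acyclic. The quotient is the direct sum of complexes $k\oplus kw\oplus w\eta T_0$. By induction, a homology class of $T_0$ with $j$ letters $\eta$ has $\eps=j$ and weight at most $3j+1$.

The homology of the whole tensor algebra is spanned by the products $h_0x_1h_1\cdots x_th_t$. Here $h_i\in H(T_0)$, and the $x_i$ are among the five other letters. Each of these satisfies $\wt(x)+1\leq3\eps(x)+7l(x)$. Adding up gives the inequality.

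The part of $L$ with $l=\eps=0$ is spanned by $w$ and the boundary $[w,w]$. The part with $l=0$ and $\eps=1$ is spanned by the elements $\operatorname{ad}_w^j(a)$ and $\operatorname{ad}_w^j(\eta)$. For $j\geq1$ we have $\operatorname{ad}_w^j(a)=\pm d\operatorname{ad}_w^{j-1}(\eta')$. For $j\geq2$ we have $\operatorname{ad}_w^j(\eta)=\pm\frac14d\operatorname{ad}_w^{j-2}[\eta,\eta]$. Finally, $\eta$ is not a cycle.
\end{proof}

\subsection{A vanishing line}

\begin{prop}\label{line}
If the cone of $\mu:M_i\to M_i$ has non-zero homology in degree $d$ and weight $m$, then
\[
m\leq7(d-m)+19i+\beta+4 .
\]
\end{prop}

\begin{proof}
The statement does not involve $G$. So we choose a framing of $S$ and regard $R$ as an $E_2$--algebra. It suffices to prove the bound after passing to associated graded objects, for filtrations which are finite in each weight.

First pass to the associated graded of the filtration by $\zeta$. This makes $\zeta$ and $\zeta'$ free generators, and $M_i$ contributes the parts with $l\leq i$. Next put $a$ and $\eta'$ in filtration $-1$, put $a'$ in filtration $-2$, and put the other cells in filtration $0$. This removes the terms $wa$ and $wa'$ from the attaching classes. What remains are the classes $\pm\{w,w\}$ and $\pm\{w,a\}$. Each spans the homology of the free algebra in its degree and multi-degree, so they are non-zero multiples of the images of $[w,w]$ and $[w,a]$. The resulting $E_2$--algebra is therefore $U_2(L)$.

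Now apply \eqref{knudsen} and filter the Lie chains by word length. The interior of $S$ has $H_c^2=k$, and $H_c^1$ has dimension $\beta$. So the homology of the associated graded is a free graded commutative algebra. For each $x$ in a homogeneous basis of $H(L)$ it has
\begin{itemize}
\item[--] one generator $x_\pt$ of degree $\wt(x)+\eps(x)-1$, and
\item[--] $\beta$ generators $x_\gamma$ of degree $\wt(x)+\eps(x)$.
\end{itemize}
The map $\mu$ becomes multiplication by $w_\pt$. Hence the homology of the cone is bounded by the span of the monomials which do not contain $w_\pt$ and have $l\leq i$.

Call $E=\text{degree}-\text{weight}$ the excess. The generators $w_\gamma$, $a_\pt$ and $[w,\eta]_\pt$ have excess zero and odd degree. Together they contribute at most $\beta+1+3$ to the weight of a monomial. We claim that every other generator except $w_\pt$ satisfies
\begin{equation}\label{slope}
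\wt\leq7E+19l .
\end{equation}
Since $\eps\leq E+1$, Lemma \ref{lie} gives $\wt\leq3E+4+7l$. If $l=0$, the same lemma shows that $E\geq1$, and \eqref{slope} follows. If $l\geq1$, then $E\geq-l-1$. So $3E\leq7E+4l+4$, and $\wt\leq7E+11l+8\leq7E+19l$. Summing \eqref{slope} over the factors of a monomial proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Fix a weight $m>26D+\beta+20$. As $S$ has non-empty boundary, $\Conf_m(S)$ has no homology above degree $m$. So $\Conf_m(S)_{hG}$ has none above degree $m+D$.

Let $d\leq m+D$ and $i\leq D$. For $m'\geq m-2$ we have
\[
8m'\geq8m-16>7(m+D)+19D+\beta+4\geq7d+19i+\beta+4 .
\]
By Proposition \ref{line}, $\mu$ is onto $H_d(M_i)$ in the weights $m$, $m-1$ and $m-2$. So every class of $H_d(M_i)$ in weight $m$ lies in the image of $\mu^3$. By \eqref{null}, the map $M_i\to M_{i+1}$ is zero on $H_d$ in weight $m$.

This map is $G$--equivariant. It thus induces zero on the terms $H_t(BG;H_d(M_i))$ of the homotopy orbit spectral sequences, in total degrees at most $m+D$. In these degrees it therefore lowers the filtration of $H_*((M_i)_{hG})$ by at least one. This filtration is concentrated in $0\leq t\leq D$. So the composite $M_0\to M_{D+1}$ induces zero on homotopy orbits in these degrees, and the theorem follows from \eqref{tower}.\qed

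\section{Kontsevich's classes}

\subsection{Derivations which rescale the pairing}
Let $(Q,\Om)$ be a block, and let $z$ be an even vector field with $[Q,z]=0$ and constant term $z_0$. The form $\Om'=L_z\Om$ is closed and $Q$--invariant. Its constant part is thus an invariant pairing for $m_2$. It can be written as $\la f\,\cdot\,,\,\cdot\,\ra$ with $f$ even and central.

\begin{prop}\label{dilation}
Suppose that $f$ is invertible and that $[f^jz_0]=0$ in $HH_*(A)$ for all $j\geq0$. Then $Z_{g,n}(A)=0$ whenever $2g-2+n>0$.
\end{prop}

\begin{proof}
The form $\Om_\lambda=\Om+\lambda\Om'$ is symplectic for all but finitely many $\lambda$. By (F1), $Z(Q,\Om_\lambda)$ is a rational function of $\lambda$. We have
\[
Z(Q,\Om_\lambda)=\lambda^{2-2g-n}Z(Q,\Om'+\lambda^{-1}\Om),
\]
and $\Om'$ is symplectic. So this function vanishes at infinity, and it suffices to show that its derivative is zero.

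Fix $\lambda$, and make $\Om_\lambda$ constant by a diffeomorphism tangent to the identity. Define a vector field $X$ by $i_X\Om_\lambda=i_z\Om$. Then $[Q,X]=0$ and $L_X\Om_\lambda=\Om'$. The constant term of $X$ is $b=(1+\lambda f)^{-1}z_0$. This is a linear combination of the $f^jz_0$, so $[b]=0$.

As a constant vector field, $b$ preserves $\Om_\lambda$, and $X-b$ vanishes at the origin. Over the dual numbers $k[\delta]$, the flow of $X-b$ therefore identifies $(Q,\Om_\lambda+\delta\Om')$ with $(Q\pm\delta[b,Q],\Om_\lambda)$. The cyclic tensors of $[b,Q]$ arise from those of $Q$ by inserting $b$ in all possible places. So the derivative is represented by $\pm Z^b\circ t$. Here $t$ attaches a leg to a ribbon graph in each of its angles, and $Z^b$ is the state sum on graphs with one leg labelled $b$.

The map $t$ is a chain map of degree one. Indeed, the only extra terms in $\partial t$ have the leg in the middle of an edge, and each of these arises from both ends of that edge with opposite signs. (It is the transfer of the circle bundle which marks a point on the boundary.)

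The cocycle $Z^b$ is the length zero part of a chain map
\[
\{\text{graphs with one leg}\}\otimes C_*(A,A)\to k .
\]
This map puts the first entry of a Hochschild chain on the leg and attaches the other entries, in order, along the boundary cycle of the leg \cite{KS,WW}. It uses no unit. Since $b$ is a Hochschild boundary, $Z^b$ is a coboundary. So is $Z^b\circ t$.
\end{proof}

Such vector fields come from the following alternative.

\begin{lem}\label{alternative}
Let $A$ be minimal and unital. If $y\notin wH$, there is an even vector field $z$ commuting with $Q$ such that $\str(L_f)\neq0$ and $[f^jz_0]=0$ for all $j\geq0$.
\end{lem}

\begin{proof}
Let $W=\{[\iota(x)]:x\in H\}\subset HH_*(A)$. By \eqref{rels} we have $c(W)=wH$, so $B[\bw]\notin W$. Since $H$ is the full dual of $HH_*(A)$, there is an odd $z\in H$ which vanishes on $W$ but not on $B[\bw]$. Represent it by a normalized Hochschild co--cycle $(z_0,z_1,\dots)$. This is an even vector field, with $z_0=\iota(z)$.

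For $b\in A$ we have
\[
\la f,b\ra=\pm\la z_1(b),1\ra=\pm z(B[b]).
\]
So $f=\pm\iota(\D z)$, and $\str(L_f)=\la f,\bw\ra\neq0$. For every $x\in H$ we get
\[
x([f^jz_0])=\pm\la\iota(x(\D z)^j),\iota(z)\ra=\pm z([\iota(x(\D z)^j)])=0 .
\]
Hence $[f^jz_0]=0$.
\end{proof}

\subsection{Blocks with nilpotent window element}

\begin{thm}\label{nil}
If $A$ is a block with nilpotent window element, then $Z_{g,n}(A)=0$ for $g\geq1$ and $n\geq106g$.
\end{thm}

\begin{proof}
We apply \S2 to the unital algebra $\tilde A$ of \S\ref{unitsec}, which has the same classes as $A$. Its window element is nilpotent by Lemma \ref{unit}. So $e=0$, and $w^3=0$ by Lemma \ref{cube}.

Suppose first that $y\in wH$. By Theorem \ref{thmC}, Proposition \ref{factor}(b) and \eqref{bounds}, the class $Z_{g,n}(\tilde A)$ pulls back to zero on $M_{g,n}/\mathbb{S}_{n-1}$. By transfer it is zero. This covers all blocks with $\bw=0$, since for them $y=0$ by \eqref{rels}.

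Now suppose that $y\notin wH$, and take $z$ from Lemma \ref{alternative}. By Lemmas \ref{unit} and \ref{blocks} we have $\tilde A\cong A_1\times A_2$. Here $A_1$ and $A_2$ are blocks with underlying algebras $(A,m_2)$ and $\Lambda(T)$. The window element of $A_2$ is zero, so $Z_{g,n}(A_2)=0$ by the first case.

Hochschild homology and cohomology split along the product. So $z$ is cohomologous to a sum of vector fields on the two factors. Adding a coboundary changes neither $z_0$ nor $f$, since $Q$ vanishes to second order. The factor $A_2$ does not contribute to $\str(L_f)$. Therefore $f$ is not nilpotent on $A_1$, and so it is invertible there. Proposition \ref{dilation} gives $Z_{g,n}(A_1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
By passing to a minimal model and adjoining a unit, we can assume that $A$ is minimal and unital. By Lemma \ref{blocks} it is then a product of blocks. The blocks with invertible window element contribute classes in $K^*$. The others contribute zero by Theorem \ref{nil}. The reverse inclusion is Theorem \ref{onedim}.\qed

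\section{The operations for surfaces with many punctures}

\subsection{Proof of Theorem \ref{thmA}}
Let $A$ be unital and regular. Put $e_0=1-e$, and let $e_1,\dots,e_N$ be the primitive idempotents of $eH$. They split the framed little discs algebra as $\cH\simeq\prod_i\cH_i$. Since $S$ is connected, $\int_S\cH$ is the direct sum of the $\int_S\cH_i$. The projection to the $i$--th summand is multiplication by $e_i$ in the collar of any one boundary circle.

By Proposition \ref{factor}(a), each matrix coefficient is thus a sum of contributions of the $\cH_i$. The $i$--th contribution is the matrix coefficient in which all arguments are multiplied by $e_i$.

\subsubsection{The nilpotent factor}
In the homology of $\cH_0$ we have $w^3=0$ by Lemma \ref{cube}, and $y$ is a multiple of $w$ by regularity. By Theorem \ref{thmC} and \eqref{bounds}, $\cH_0$ contributes zero for $s\geq53(2g+r)$. If $H(A)$ has no simple factor, then $e=0$ by Lemma \ref{window}. This proves the last assertion of the theorem.

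\subsubsection{The simple factors}
Let $i\geq1$. The space $e_i\cap HH_*(A)$ is spanned by a class $\a_i$ with $e_i(\a_i)=1$. Write
\[
c(\a_i)=\theta_ie_i,\qquad e_iw=\delta_ie_i .
\]
The scalars $\theta_i$ and $\delta_i$ are non-zero by Lemma \ref{cube} and the definition of $e$. Since $w=c([1])$, we have $e_i\cap[1]=\theta_i^{-1}\delta_i\a_i$.

Let $z^i_{g,s}\in H^*(\G_{g,1}^s)$ be the matrix coefficient with the single argument $\a_i$. By means of $c$, all incoming circles but one can be turned into outgoing ones. Inserting $e_i$ at an outgoing circle caps it with a disc. So each contribution of $\cH_i$ is a multiple of the pull-back of $z^i_{g,s}$ along $\G_{g,r}^s\to\G_{g,1}^s$. This map respects the $\kappa$ classes, because the $\psi$ class of a parameterized boundary vanishes. It remains to show that $z^i_{g,s}\in K^*$.

We begin as in \cite{Te}. The classes $z^i_{g,s}$ are multiplicative under gluing two surfaces to a pair of pants, and their terms of degree zero are $\theta_i^g\delta_i^s$. After division by these terms they define a group-like stable class. For $g,s\to\infty$ the cohomology of $\G_{g,1}^s$ is the polynomial ring on the primitive classes $\kappa_j$ and $\Psi_j$, where $\Psi_j$ is the sum of the $\psi^j$ over the punctures \cite{H1,MW,BT}. Hence, for all $g$ and $s$,
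\[
z^i_{g,s}=\theta_i^g\delta_i^s\exp(\ell_i),\qquad \ell_i=\sum_{j\geq1}(a_{ij}\kappa_j+b_{ij}\Psi_j).
\]

We claim that all $b_{ij}$ vanish. The matrix coefficient with the argument $[1]$ is the pull-back of $Z_{g,s+1}(A)$ to $\G_{g,1}^s$. For $s\geq106g+53$ it is
\[
\sum_{i\geq1}\theta_i^{g-1}\delta_i^{s+1}\exp(\ell_i),
\]
and by Theorem \ref{thmB} it is a polynomial in the $\kappa$ classes. In any fixed range of degrees the $\kappa_j$ and $\Psi_j$ are algebraically independent once $g$ is large. We may then differentiate with respect to $\Psi_j$, and find
\[
\sum_{i\geq1}b_{ij}\,\theta_i^{g-1}\delta_i^{s+1}\exp(\ell_i)=0
\]
in that range, for all large $g$ and all $s\geq106g+53$. The expressions $\theta^{g-1}\delta^{s+1}\exp(\ell)$ belonging to distinct triples $(\theta,\delta,\ell)$ are linearly independent, provided the range of degrees is large enough. Equal triples have equal $b_{ij}$. So $b_{ij}=0$, and all matrix coefficients lie in $K^*$.

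\subsubsection{The reverse inclusion}
Let $A_0$ be one dimensional with $m_2\neq0$. By Lemma \ref{unit}, the window element of $\tilde A_0$ vanishes on the factor on which it is nilpotent. So $(1-e)y=0$ by \eqref{rels}, and $\tilde A_0$ is regular. Insert $[1]$ at the incoming circles and $w$ at the outgoing ones. The resulting matrix coefficient is the pull-back of $Z_{g,r+s}(A_0)$. These classes span $K^*$ by Theorem \ref{onedim}.\qed

\subsection{String topology}
We prove the Corollary. The operations of \cite{WW} are the duals of the operations \eqref{action} for a finite dimensional Poincar\'e duality model $A$ of $M$ \cite{LS}. This algebra is strict, hence regular, and $H(A)=H^*(M)$ has no simple factor.

The pairing $c$ has degree zero. The space $HH_*(A)=H^*(LM)$ is non-negatively graded, and $[1]$ spans its part of degree zero. So the image of $c$ is spanned by $w$.

A surface with $p$ incoming circles is obtained from a surface with one incoming circle by gluing annuli to $p-1$ of its outgoing circles. This gluing is a homotopy equivalence of moduli spaces. Each matrix coefficient on $\G_{g,p+q}$ is therefore a multiple of one in which $w$ is inserted at these $p-1$ circles. The latter is pulled back from a matrix coefficient on $\G_{g,q+1}^{p-1}$. By Theorem \ref{thmA} it vanishes for $p-1\geq53(2g+q+1)$.\qed

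\end{document}
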